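# Knapsack in Truly Less Than $n/\varepsilon$ and $n\cdot w_{\max}$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a $(1-\varepsilon)$-approximation for 0-1 Knapsack in time $\tilde O(n+n^{1-\delta}/\varepsilon)$, and an exact algorithm in time $\tilde O(n+n^{1-\delta}w_{\max})$. The bounds hold whenever $1/\varepsilon$, respectively $w_{\max}$, is at most a polynomial in $n$. The constant $\delta>0$ depends only on the degree of that polynomial.

## 1. Introduction

A Knapsack instance has $n$ items with positive integer weights $w_i$ and profits $p_i$, and a capacity $W$. Subset Sum is the case $p_i=w_i$. Throughout, $B\ge\log n$ bounds the bit length of each input number, and $\tilde O$ hides factors polynomial in $B$.

### Previous results

The main known bounds are below, where $c>0$ denotes small constants.

| Problem | Few items | Many items |
|---|---|---|
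| Approximate Subset Sum | $O(n/\varepsilon)$ [GL] | $\tilde O(n+\varepsilon^{-2+c})$ [BN, AV] |
| Approximate Knapsack | $\tilde O(n^{3/2}/\varepsilon)$ [Ch] | $\tilde O(n+\varepsilon^{-1.981})$ [CLMZ3] |
| Exact Knapsack, by $w_{\max}$ | $\tilde O(n^{3/2}w_{\max})$ [HX] | $\tilde O(n+w_{\max}^{2-c})$ [Zh] |
| Exact Knapsack, by $W$ | $O\big(n+nW\frac{\log\log\log n}{\log\log n}\big)$ [SS] | $\tilde O(n+W^{2-c})$ [AV] |

The right column rests on the refutation of the min-plus convolution hypothesis by Alman and Vassilevska Williams [AV]. The left column leaves three questions.

1. Is $n/\varepsilon$ optimal for Subset Sum when $\varepsilon\ll1/n$? Bringmann and Nakos asked this in [BN].
2. Can Knapsack reach even $n/\varepsilon$ [CLMZ2], or $n\,w_{\max}$ [Br]?
3. Can Bellman's $O(nW)$ bound be beaten by a polynomial factor when, say, $W=n^2$? See [SS].

### New results

**Theorem 1.** For every $\kappa\ge1$ there are $\delta>0$ and randomized algorithms that achieve the following with high probability.

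- (a) If $1/\varepsilon\le n^\kappa$, they find a feasible Knapsack solution of profit at least $(1-\varepsilon)\mathrm{OPT}$ in time $\tilde O(n+n^{1-\delta}/\varepsilon)$.
- (b) If $w_{\max}\le n^\kappa$, they find an optimal solution in time $\tilde O(n+n^{1-\delta}w_{\max})$. The same holds with $p_{\max}$ in place of $w_{\max}$.

Since we may assume $w_{\max}\le W$, this answers all three questions for polynomially related parameters. Taking $\kappa=1/\eta$, and using [Ch, HX] outside that range, gives a bound with no restriction.

**Corollary 2.** For every fixed $\eta\in(0,1]$, Knapsack can be approximated in time $\tilde O(n/\varepsilon^{1+\eta})$ and solved exactly in time $\tilde O(n\,w_{\max}^{1+\eta})$.

Our $\delta$ is very small and tends to $0$ as $\kappa$ grows. When $n$ is close to $1/\varepsilon$ or $w_{\max}$, the right column remains better.

### Method and credit

Section 2 speeds up min-plus convolution when one argument has far fewer entries than the other. It uses the idea of [AV] of pruning a bilinear algorithm to the outputs that are needed. Chan, Itakura, Ma and Yu [CIMY] refute the $k$-SUM hypothesis for odd $k$. I have not seen their proof, and it may contain an unbalanced bound like Theorem 5, so I claim no priority for that step.

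Sections 3–7 reduce Knapsack to such convolutions, of total size only slightly above $1/\varepsilon$. Covering by Macbeath regions, exposing hidden integer coordinates and repairing with a reserve were introduced for exact problems by Jin and Mao [JM] and by Chen, Mao and Zhang [CMZ1, CMZ2]. Our recursion has the same outline as [CMZ2], which takes time $w_{\max}^{2+\eta}$ on Knapsack. Here it must work at resolution $\varepsilon$, and it must spend much less than $n$ time per table entry.

We prove the following statement.

**Theorem 3.** For every $\kappa$ there is $\delta>0$ with this property. We are given rationals $v_1,\dots,v_n\in[-1,1]$ and $t$, integers $c_1,\dots,c_n,\beta_0$, and $\varepsilon$ with $n^{1/3}\le1/\varepsilon\le n^\kappa$. Suppose some $x\in\{0,1\}^n$ has $|vx-t|\le\varepsilon$ and $cx\le\beta_0$. Then, with high probability and in time $\tilde O(n^{1-\delta}/\varepsilon)$, we find $x'\in\{0,1\}^n$ with $|vx'-t|\le2\varepsilon$ and $cx'\le\beta_0$.

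Without the promise, the algorithm returns such an $x'$ or fails, within the same time.

*Proof of Theorem 1.* Discard items heavier than $W$. If the parameter $1/\varepsilon$, $w_{\max}$ or $p_{\max}$ is at most $\sqrt n$, the known quadratic algorithms [CLMZ1, Mao, Br, Jin] take time $\tilde O(n)$. So assume it is larger.

For (a), set $v_i=p_i/p_{\max}$, $c_i=w_i$ and $\beta_0=W$. Add zero-cost items of value $-2^{-j}$ for $1\le j\le\lceil\log(1/\varepsilon)\rceil$. The greedy profit $G$ satisfies $G\le\mathrm{OPT}\le G+p_{\max}$, so the promise holds whenever $G\le tp_{\max}\le\mathrm{OPT}$. Binary search on $t$ yields profit at least $\mathrm{OPT}-3\varepsilon p_{\max}\ge(1-3\varepsilon)\mathrm{OPT}$. Rescaling $\varepsilon$ gives (a). The choice $\varepsilon=1/(4p_{\max})$ gives (b) for $p_{\max}$.

For $w_{\max}$, assume that not all items fit. Some optimal solution then has weight above $W-w_{\max}$. Add zero-profit items whose weights are the powers of two up to $w_{\max}$, so that some optimal solution has weight exactly $W$. Set $v_i=w_i/w_{\max}$, $c_i=-p_i$, $t=W/w_{\max}$ and $\varepsilon=1/(3w_{\max})$, and binary search on $\beta_0$. ∎

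## 2. Unbalanced min-plus convolution

Notation in this section is local to it.

**Lemma 4** (evaluation and interpolation on down-sets, cf. [HS]). Let $\mathcal D\subseteq\{0,\dots,r\}^L$ be closed downward. Let $f,g$ be homogeneous polynomials with exponent vectors in $\mathcal D$. The coefficients of $fg$ at all exponents in $\mathcal D$ can be computed with $O(rL|\mathcal D|)$ arithmetic operations.

*Proof.* Rewrite $f$ and $g$ in the basis $\prod_l\binom{t_l}{u_l}$, one variable at a time. Exponents only decrease, so they stay in $\mathcal D$.

Next evaluate both at all points of $\mathcal D$, again one variable at a time. Since $\binom vu=0$ for integers $u>v\ge0$, each entry depends only on entries below it. Multiply the values.

Finally compute the forward differences $\partial^\gamma(fg)(0)$ for $\gamma\in\mathcal D$ in the same way. If $|\gamma|=\deg fg$, then $\partial^\gamma$ kills every monomial of that degree other than $\mathbf t^\gamma$, which it maps to $\prod_l\gamma_l!$. ∎

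**Theorem 5.** For every $\kappa$ there is $\delta_0>0$ with this property. Given sets $X,Y,Z$ of $B$-bit integers with $|X|\le n$ and $|Y|,|Z|\le m$, where $n\le m\le n^\kappa$, we can compute $Z\cap(X+Y)$ in time $\tilde O(n^{1-\delta_0}m)$ with error probability $2^{-B}$.

*Proof.* We may assume that $n$ is large and $B\le n$.

*Digit distributions.* Let $q$ be a large constant and $s_j=\binom{2j}j4^{-j}$. The $s_j$ decrease, $s_j=\Theta((j+1)^{-1/2})$, and $\sum_{i\le j}s_is_{j-i}=1$. Let $\sigma$ be the distribution on $\{0,\dots,q-1\}$ with $\sigma_j\propto s_j(1-1/q)^j$, and let $\rho=\sigma*\sigma$.

Then $\rho_j$ is proportional to $(1-1/q)^j$ times a sum that equals $1$ for $j<q$ and decreases afterwards. So $\rho$ is **strictly decreasing** on $\{0,\dots,2q-2\}$. Since $\sum\sigma_j^2=O(\log q/q)$, the entropies satisfy
$$\log q-O(\log\log q)\le H(\sigma)<H(\rho)\le\log 2q.$$

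Let $L$ be such that all $L\sigma_i\sigma_j$ are integers. Let $\mathcal A,\mathcal C\subset\mathbb N^L$ be the sets of vectors whose digit frequencies are exactly $\sigma$ and $\rho$. Let $\mathcal T$ be the set of pairs in $\mathcal A^2$ with sum in $\mathcal C$. It contains all pairs with joint frequencies $\sigma\otimes\sigma$. So, up to factors $L^{O(1)}$,
$$|\mathcal A|=2^{LH(\sigma)},\qquad|\mathcal C|=2^{LH(\rho)},\qquad|\mathcal T|=|\mathcal A|^2.$$
By symmetry, each $\gamma\in\mathcal C$ is the sum of at most $|\mathcal A|^2/|\mathcal C|$ pairs.

Take the least admissible $L$ with $|\mathcal C|\ge C_0nmB$, for a large constant $C_0$. Then $L=\Theta(\log n)$, $|\mathcal C|=\tilde O(nm)$ and $|\mathcal A|\le|\mathcal C|/n^{\Omega(1)}$. If $q$ is large in terms of $\kappa$, we also have $(2q)^L\le n^{1/4}|\mathcal A|$.

*One trial.* Subsample $X$ at rate $2^{-j}$, for a random integer $0\le j\le\log n+1$. Pick a random prime $p\in[10|\mathcal A|,20|\mathcal A|]$, a random linear map $\Lambda:\mathbb Z^L\to\mathbb Z_p$, and random shifts $s,s'\in\mathbb Z_p$. Form
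$$f=\sum_{\substack{x\in X,\ \alpha\in\mathcal A\\ \Lambda\alpha+s\equiv x}}x\,\mathbf t^\alpha,\qquad g=\sum_{\substack{y\in Y,\ \beta\in\mathcal A\\ \Lambda\beta+s'\equiv y}}\mathbf t^\beta .$$
For each $z\in Z$, list all $\gamma\in\mathcal C$ with $\Lambda\gamma+s+s'\equiv z$. Let $\mathcal D$ be the downward closure of the listed vectors.

Drop the terms of $f,g$ outside $\mathcal D$, and compute the listed coefficients of $fg$ by Lemma 4. Accept $z$ if one of its coefficients is a number $x\in X$ with $z-x\in Y$. No $z$ is accepted wrongly.

*Time.* To list the vectors, tabulate $\Lambda$ on a coordinate sub-box of $\{0,\dots,2q-2\}^L$ of size $\Theta(|\mathcal A|)$. For each $z$, try the $O(n^{1/4})$ settings of the other coordinates. The expected number of matches is $O(mn^{1/4})$.

To bound $|\mathcal D|$, choose a constant $\theta>0$ with $\binom{L+\lceil\theta L\rceil}{L}\le n^{1/4}$. In expectation, $O(m\sqrt n)$ points lie at most $\theta L$ unit steps below a listed vector.

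For the other points, use the probability measure $\rho^{\otimes L}$. Each point of $\mathcal C$ has probability $2^{-LH(\rho)}$. Each unit step down multiplies this by at least a constant greater than $1$. So at most $2^{LH(\rho)-\Omega(L)}$ points lie more than $\theta L$ steps below $\mathcal C$. A trial therefore takes expected time $\tilde O(n^{1-\delta_0}m)$.

*Success.* Let $z\in Z\cap(X+Y)$. With probability $\Omega(1/\log n)$, subsampling leaves exactly one pair with $x+y=z$.

A nonzero $O(B)$-bit integer is divisible by $p$ with probability $O(B/|\mathcal A|)$, and $|\mathcal A|\ge n^{3/4}mB$. So with probability at least $1/2$ both of the following hold:

- Neither $x$ nor $y$ is congruent to another element of its set.
- At most $1+O(nmB/|\mathcal A|)$ pairs have $x'+y'\equiv z$.

Fix such a $p$. For $(\alpha,\beta)\in\mathcal T$, the event that $\Lambda\alpha+s\equiv x$ and $\Lambda\beta+s'\equiv y$ has probability $p^{-2}$. Conditioned on it, $\Lambda$ is still uniform. Hence $x$ or $y$ has a second preimage in $\mathcal A$ with conditional probability at most $1/5$.

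Any other term of $fg$ at $\alpha+\beta$ needs a pair with $x'+y'\equiv z$, and a decomposition $\alpha'+\beta'$ with $\alpha'\ne\alpha$ and $\Lambda(\alpha'-\alpha)\equiv x'-x$. This has conditional probability at most
$$\Big(1+O\Big(\frac{nmB}{|\mathcal A|}\Big)\Big)\frac{|\mathcal A|^2}{|\mathcal C|\,p}\le\frac14 .$$
If neither failure occurs, the coefficient is $x$ and $z$ is accepted. These good events are disjoint for different pairs $(\alpha,\beta)$, because the preimages are unique. Their total probability is at least $|\mathcal T|/(2p^2)=L^{-O(1)}$. So $\tilde O(1)$ trials suffice, each aborted if it runs too long. ∎

**Corollary 6.** Let $f,g$ be partial functions $\mathbb Z^d\to\mathbb Z$, with $d=O(1)$ and $O(B)$-bit data. Suppose they have at most $\min(n,m)$ and $m$ entries, where $m\le n^\kappa$. Then $\min_u\big(f(u)+g(z-u)\big)$ can be computed for $m$ given points $z$ in time $\tilde O(n^{1-\delta_0}m)$.

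*Proof.* Shift the values to be nonnegative. Let $h_j(z)$ be the answer for $\lfloor f/2^j\rfloor$ and $\lfloor g/2^j\rfloor$. For large $j$ it is $0$ or $\infty$, and $h_j(z)\in2h_{j+1}(z)+\{0,1,2\}$. Encode (position, value) pairs as integers, and test the three candidates by Theorem 5 with $\min(n,m)$ in place of $n$. ∎

## 3. Set-up for Theorem 3

Let $\delta_0=\delta_0(\kappa+2)$, and let $\delta$ be a sufficiently small absolute constant times $\delta_0$. Assume $n$ is large and $|t|\le n+1$.

Constants in $O(\cdot)$ may depend on $\kappa$ and on the recursion depth, which will be bounded in terms of $\kappa$. In $K^{O(1)}$, $R^{O(1)}$ and $\ell^{O(1)}$ the exponent is absolute. For a symmetric convex set $P$, we write $\|\cdot\|_P$ for its gauge and $O(P)$ for a constant dilate. We set $\infty\cdot0=0$. Where the algorithm needs a constant, it uses the one supplied by the analysis.

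### Standard tools

**(T1) Linear programs.** Consider an LP with $O(n)$ variables in $[0,1]$ and $k=O(\log n)$ other constraints, with $\tilde O(1)$-bit integer data. An optimal dual solution, and an optimal vertex with at most $k$ fractional coordinates, can be found in time $\tilde O(n)$. Apply the ellipsoid method [GLS] to the $(k+1)$-dimensional image of the cube, over which linear optimization is one pass through the variables. Then remove excess fractional coordinates by Gaussian elimination.

**(T2) Barycentric spanners** [AK]. For a symmetric polytope of dimension $O(\log n)$, $\tilde O(1)$ linear optimizations with $\tilde O(1)$-bit outputs find independent points $w_j$ of the polytope such that all its points have the form $\sum t_jw_j$ with $|t_j|\le2$.

**(T3) Lattice points.** Let $P\subset\mathbb R^d$ be bounded, symmetric and convex, and let $\Gamma$ be a lattice. A translate of $sP$ contains at most $(4s+1)^d|\Gamma\cap P|$ lattice points, since it is covered by that many translates of $P/2$. In fixed dimension, Lenstra's algorithm [Le] and bisection list the lattice points of a polytope with $O(1)$ facets in time $\tilde O(1)$ each.

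**(T4) Lattice reduction.** In rank at most $q$, shortest and closest vectors can be approximated within $2^{o(q)}$ in polynomial time (Schnorr and Kannan; see [MG]). The covering radius of a lattice $L$ is at most $q/\lambda_1(L^*)$ [Ba].

**(T5) Steinitz lemma** (see [EW]). Vectors of norm at most $1$ in a $d$-dimensional normed space that sum to zero can be ordered so that all partial sums have norm at most $d$.

### Parameters

Let $\tau\in[n,2n)$ and $K=\Theta(n^\delta)$ be powers of two. Put $R=K^{20}$ and $\Delta=\lceil5\tau/\varepsilon\rceil$. Give item $i$ the *size* $\Delta v_i$, rounded to the nearest integer. Add $2\tau$ *slack items* of size $1$ and cost $0$.

Sizes will acquire further integer coordinates. In any dimension $d$, define
$$\Gamma_\ell=\tfrac{\tau}{K\ell^2}\mathbb Z\times\mathbb Z^{d-1},\qquad U_\ell=\{y:|y_1|\le\ell\Delta\}.$$
Write $\Gamma$ and $U$ for the case $\ell=K^5$, and $g=\tau/K^{11}$ for the spacing of $\Gamma$. The *mass* of a set $P$ is $\nu(P)=|\Gamma\cap P\cap U|$.

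For symmetric convex $P$, refining the grid or widening the slab by a factor $s$ multiplies this count by $O(s)$. To see this, split into cosets or slices and apply (T3).

### Nodes

A recursion node consists of:

- a set $X$ of live items, with columns $a_i\in\mathbb Z^d$ forming a matrix $A$;
- a symmetric polyhedron $D$ with $O(1)$ facets, and a base vector $x^D\in\{0,1\}^X$;
- a list of *states* $(b,\beta)$, each an integer position and an integer budget.

We maintain three invariants.

**(N1)** The first row of $A$ holds the sizes. Slack columns equal $e_1$, and all but $O(K^2)$ slack items are live. Columns, positions and points of $D\cap U$ have coordinates $n^{O(1)}$.

**(N2)** We have $\|e_1\|_D=O(1/\tau)$ and $\|a_i\|_D\le1/K$. Differences of positions lie in $\Gamma\cap O(D\cap U)$.

**(N3)** Each state represents an assignment to the removed items. Its cost is $\beta_0-\beta$, and its total size plus $b_1$ is within $O(\tau/K)$ of a root position.

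The root has $d=1$, $D=\mathbb R$ and $x^D=0$. Its states are $(b,\beta_0)$ for all multiples $b$ of $g$ with $|b-\tau-\Delta t|\le\varepsilon\Delta+2\tau$.

A *completion* of a state is an $x\in\{0,1\}^X$ with $cx\le\beta$ and $|(Ax-b)_1|\le\tau/2$. The algorithm stops at the first completion. Combine it with the assignment in (N3) and drop the slack items. The result $x'$ has $cx'\le\beta_0$ and $|vx'-t|\le\varepsilon+5\tau/\Delta\le2\varepsilon$, as required.

A state is *tracked* if it has a *witness*. This is an $x^*\in\{0,1\}^X$ with $Ax^*=b$ and $cx^*\le\beta$, which has at least $\tau-O(\tau/K)$ slack items at each of the values $0$ and $1$, and satisfies
$$\sum_i\|a_i\|_D\,|x_i^*-x_i^D|=O(1).\tag{1}$$
Under the promise, the root has a tracked state.

## 4. Geometry of the relaxation

Let $\phi(b)=\min\{cx:Ax=b,\ x\in[0,1]^X\}$, a convex function, and let $\mathrm{gap}(x)=cx-\phi(Ax)$. For $\phi(b)<\infty$ and a *height* $h>0$, define the symmetric polytope
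$$S(b,h)=\{y:\phi(b+y)+\phi(b-y)\le2\phi(b)+h\}.$$

For $S=S(b,h)$, tools (T1) and (T2) give the following data in time $\tilde O(n)$.

- An optimal vertex $\bar x$ at $b$, its nearest-integer rounding $x^0$, and an optimal dual vector $\lambda$.
- The reduced costs $r_i=|c_i-\lambda a_i|$.
- A cross-polytope $Q=\mathrm{conv}(\pm w_j)$ with $Q\subseteq S\subseteq2dQ$.
- The weights $\mu_i=\|a_i\|_Q+r_i/h$.

By complementary slackness, every $x\in[0,1]^X$ satisfies
$$cx=\phi(b)+\lambda(Ax-b)+\sum_ir_i|x_i-\bar x_i|.\tag{2}$$
Call the last sum the *excess* of $x$. The least excess at $b+y$ is $\psi(y)=\phi(b+y)-\phi(b)-\lambda y\ge0$. Thus $S=\{y:\psi(y)+\psi(-y)\le h\}$.

**Lemma 7.**

- (a) $S(b,sh)\subseteq sS$ for $s\ge1$.
- (b) If $b'\in b+\frac12S$, then $\frac13S\subseteq S(b',h)\subseteq2S$.
- (c) If $x\in[0,1]^X$ has $Ax\in b+S$ and $\mathrm{gap}(x)\le2h$, then $\sum_i\mu_i|x_i-\bar x_i|=O(1)$.

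*Proof.* Part (a) follows from convexity and $\psi(0)=0$.

For (b), write $b'=b+u/2$ with $u\in S$. If $y\in S$, then
$$\psi(\tfrac{u+y}2)+\psi(\tfrac{u-y}2)\le\psi(u)+\tfrac h2\le\tfrac32h.$$
So $y/2\in S(b',3h/2)$, and (a) gives the first inclusion. If $y\in S(b',h)$, use $\pm\frac23y=\frac23(\frac u2\pm y)+\frac13(-u)$ to get
$$\psi(\tfrac23y)+\psi(-\tfrac23y)\le\tfrac23(\psi(u)+h)+\tfrac23\psi(-u)\le\tfrac43h .$$
So $y\in2S$ by (a).

For (c), let $y=Ax-b$. The excess of $x$ is $\mathrm{gap}(x)+\psi(y)\le3h$, which bounds the terms $r_i/h$.

For $J\subseteq X$ let $z=\sum_{i\in J}(x_i-\bar x_i)a_i$. The two hybrids of $x$ and $\bar x$ along $J$ show that $\psi(z),\psi(y-z)\le3h$. Since $\psi(-y)\le h$, we get $\psi(\pm z/2)\le2h$, and so $z\in8S$.

The norm $\|\cdot\|_Q$ is the $\ell_1$ norm in the basis $(w_j)$. For each coordinate in this basis, let $J$ be the set of terms that are positive there, and then the set of those that are negative. Summing these $2d$ bounds gives $\sum_i\|a_i\|_Q|x_i-\bar x_i|=O(1)$. ∎

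## 5. Progress or rounding

Let $\Lambda(X)$ be the lattice generated by the columns of $X$. Let $\Phi(X)$ be the largest index $[\Lambda(X):\Lambda(J)]$ over maximal independent subsets $J\subseteq X$. Our potential is
$$\Psi(X)=\Phi(X)\,K^{\mathrm{rank}(X)/4}\ge1.$$

Deleting items never increases $\Phi$. Indeed, extend a basis $J'$ of $X'\subseteq X$ to a basis $J$ of $X$. Then $\Lambda(X')/\Lambda(J')$ embeds in $\Lambda(X)/\Lambda(J)$. If the ranks are equal, then moreover $\Phi(X')\le\Phi(X)/[\Lambda(X):\Lambda(X')]$.

Write $x\oplus T$ for $x$ with the coordinates in $T$ flipped, and $r(T)=\sum_{i\in T}r_i$.

**Lemma 8 (the test).** There is $K_0=n^{o(1)}$ such that the following holds. Suppose the slack items have $\mu_i=O(1/\tau)$ at $(b,h)$. In time $\tilde O(nK^2)$ we obtain one of three outcomes.

**Reduce.** A subset $X'\subset X$.

**Lift.** A subset $X'$, a new integer row $(m_i)_{i\in X'}$ that vanishes on slack items, and a vector $\theta\in[-1,1]^d$. The residuals $\tilde m_i=m_i-\theta a_i$ satisfy $|\tilde m_i|\le K_0/K$, and
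$$\sum_i|\xi_i\tilde m_i|\le K_0\quad\text{whenever }\xi\in[-1,1]^{X'}\text{ and }\sum_i\mu_i|\xi_i|\le1.\tag{3}$$

In both of these outcomes, $\Psi$ drops by a factor of at least $K^{1/4}$. Kept items have $\mu_i\le2K^{-2}$, and all but $K^2$ of the removed items have $\mu_i>K^{-4}$.

**Dense.** All items have $\|a_i\|_Q\le K^{-3}$, and we obtain a sublattice $\Lambda_0\subseteq\Lambda(X)$ of index at most $K$ with this property. Let $b'\in b+\frac18Q$. Let $T$ be a set of at most $K$ items with columns outside $\Lambda_0$, such that $b'-A(x^0\oplus T)\in\Lambda_0$. Then in time $\tilde O(K^2(n+\nu(Q\cap D)))$ we can find $x\in\{0,1\}^X$ with
$$|(Ax-b')_1|\le\tau/K,\qquad cx\le\phi(b)+\lambda(b'-b)+r(T)+h.\tag{4}$$

*Proof.*

**Step 1: large items.** Suppose some column $a$ has $\|a\|_Q>K^{-3}$. Return Reduce with $X'=\{i:\mu_i\le K^{-4}\}$. If the rank drops, we are done. Otherwise, in any basis of $X'$ the vector $a$ has a coefficient exceeding $K/d$ in absolute value. Exchanging $a$ into that basis shows $\Phi(X)\ge(K/d)\Phi(X')$.

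From now on all items have $\|a_i\|_Q\le K^{-3}$.

**Step 2: coordinates.** Call a list of vectors *dissociated* if its subset sums are distinct. By (N1) and counting, dissociated lists of columns, or of columns rounded to $\Gamma$, have length at most $q=O(\log n)$. Let $\alpha=n^{o(1)}$ be the approximation factor in (T4), and put $\rho=q\alpha$.

A *frame* of an item set is a subset of at most $q$ items that represents every column of the set with integer coefficients of $\ell_1$ norm at most $\rho$. We compute one in time $\tilde O(n)$ by scanning the distinct columns.

For each column, find an integer representation in the current frame, and shorten it by approximate closest vector search in the kernel lattice. If there is none, or its norm still exceeds $\rho$, add the column to the frame. An added column has no $\{0,\pm1\}$ representation, so the frame stays dissociated. Equal columns receive equal representations.

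Let $Z_1$ be the set of *cheap* items, those with $r_i\le h/K^2$. It includes the slack items. Let $E_j$ be a frame of $Z_j$, and put $Z_{j+1}=Z_j\setminus E_j$. The lattices $\Lambda(E_j)=\Lambda(Z_j)$ change $O(\log n)$ times, since each change lowers the rank or at least halves $\Phi$. So for $M=\lceil K^{3/2}\rceil$ we find $j=O(M\log n)$ with $\Lambda(Z_{j-M})=\Lambda(Z_{j+M})$.

Call $E_{j-M}\cup\dots\cup E_{j-1}$ the *reserve*. Let $E$ be the matrix of $E_j$. For $i\in Z_j$, write $a_i=EY_i$ with $Y_i$ integral and $\|Y_i\|_1\le\rho$.

Now trim $Z_j$. Successively extract $K+1$ disjoint maximal independent subsets of the vectors $Y_i$. If their sizes differ, delete them all and repeat, which lowers the rank. Otherwise put them back and stop.

Call the result $X_0$. The span $V$ of its vectors $Y_i$ survives the deletion of any $K$ items. We trimmed at most $(K+1)q^2<M$ items, so one of $E_j,\dots,E_{j+M}$ is intact. Hence $\Lambda_0:=\Lambda(X_0)$ contains all reserve columns. At most $K^2-K$ cheap items lie outside $X_0$.

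If $[\Lambda(X):\Lambda_0]>K$, possibly infinite, return Reduce with $X'=X_0$.

**Step 3: a hidden coordinate.** Let $\Xi=\{\xi\in[-1,1]^{X_0}:\sum\mu_i|\xi_i|\le1\}$. Linear optimization over $\Xi$ is a fractional knapsack problem, so (T2) gives a spanner $Y\xi^1,\dots,Y\xi^k$ of $Y\Xi$. Declare it an orthonormal basis of $V$. Points of $Y\Xi$ then have length at most $2q$.

Let $\Lambda_Y$ be the lattice generated by $\{Y_i:i\in X_0\}$, and let $L=\Lambda_Y\cap\ker E$. If $L\ne0$, compute an approximately shortest nonzero $\zeta\in L^*$. Suppose $|\zeta|\le8q^2\alpha^2$, and put $K_0=16q^3\alpha^2$.

Since $L$ is primitive in $\Lambda_Y$, the functional $\langle\zeta,\cdot\rangle$ on $L$ extends to an integer functional $m$ on $\Lambda_Y$. The difference $m-\langle\zeta,\cdot\rangle$ vanishes on $V\cap\ker E$, so it equals $\theta E$ on $V$ for some $\theta$. Set $m_i=m(Y_i)$. Then $\tilde m_i=\langle\zeta,Y_i\rangle$, and (3) holds on all of $X_0$.

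Any $K$ items of $X_0$ have total $\mu$-weight at most $1$. Obtain $X'$ by deleting the $K$ items with the largest $|\tilde m_i|$. By (3), the rest have $|\tilde m_i|\le K_0/K$.

Subtracting integer multiples of rows of $A$ from $m$ leaves $\tilde m$ unchanged. Do this to make $|\theta_l|\le1$ for $l\ge2$ and $m_i=0$ on slack items. Then $|\theta_1|$ is the absolute residual of a slack item, so it is at most $1$ as well.

The new row is independent of the old rows on $X'$. Otherwise, since the $Y_i$ with $i\in X'$ still span $V$, the functional $m$ would vanish on $L$.

Identify $\Lambda(X')$ with a standard integer lattice, so that all old maximal minors are at most $\Phi(X')$ in absolute value. In a new maximal minor, replace the row $m$ by $\tilde m$ and expand along it. The new value of $\Phi$ is at most $(d+1)(K_0/K)\Phi(X')\le K^{-1/2}\Phi(X)$, while the rank rises by at most one. Return Lift.

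**Step 4: rounding.** In the remaining case, return Dense. By (T4), for any point of $V\cap\ker E$ we can find a point of $L$ within distance $1/(8q)$. We now construct $x$.

*Switches.* Round the first coordinates of the reserve columns to $\Gamma$. Extract $2q^2\rho^2$ disjoint maximal dissociated subsets of these rounded vectors. This can be done by tabulating signed sums, which all lie in $\Gamma\cap Q\cap D\cap U$. Fewer than $M$ items are used, so some reserve frame $E'$ is untouched.

By maximality, each rounded column of $E'$ is a $\{0,\pm1\}$ combination of each extracted subset. The subset therefore has an "off" setting and an "on" setting whose rounded sums differ by that column. Allot $q\rho^2$ such switches to each column of $E'$ and each sign.

For integral $e$ with $\|e\|_1\le q\rho$, the vector $Ee$ is an integer combination of $E'$ of norm at most $q\rho^2$. So turning switches on adds $Ee$ to the sum. The only error is in the first coordinate, and it is at most $n^{o(1)}g\le\tau/K$.

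*Room.* Let $\mathcal R$ be the set of vectors $A\xi$, where $\xi$ is supported on $X_0$, $\bar x+\xi\in[0,1]^X$ and $\sum r_i|\xi_i|\le h$. Every $y\in Q$ has such a representation apart from the support condition. In it, the coordinates outside $X_0$ have total absolute value at most $2K^2$. So $Q\subseteq\mathcal R+\frac2KQ$. Comparing support functions gives $\frac34Q\subseteq\mathcal R$.

*A fractional solution.* Outside $X_0$, set $x=x^0\oplus T$, except that all switches are off. The set $T$ avoids the reserve. Put
$$u=\sum_{i\notin X_0}(x_i-\bar x_i)a_i-(b'-b),\qquad s_i=\frac1{8q}\sum_l|\xi^l_i|.$$
Then $\|u\|_Q\le\frac14$, $s_i\le\frac18$ and $\sum\mu_is_i\le\frac18$.

Let $\xi'$ move each $\bar x_i$ with $i\in X_0$ to the nearest point of $[2s_i,1-2s_i]$. Then $\|A\xi'\|_Q\le\frac14$. By (T1), find $\xi''$ representing $-A\xi'-2u\in\mathcal R$.

On $X_0$, set $x=\bar x+(\xi'+\xi'')/2$. Now $Ax=b'$ and $s_i\le x_i\le1-s_i$ on $X_0$. The excess on $X_0$ is at most $5h/8$.

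*An integral solution.* Reserve columns lie in $\Lambda_0$, so the hypothesis on $T$ gives $EYx\in\Lambda_0=E\Lambda_Y$. Therefore $Yx\in\Lambda_Y+(V\cap\ker E)$.

We can thus move $Yx$ into $\Lambda_Y$ by a vector of $V\cap\ker E$ of length at most $1/(8q)$. Writing this vector in the spanner realizes the move by changing each $x_i$ by at most $s_i$. This adds at most $h/8$ to the excess.

Next minimize $cx$ on $X_0$ with $Yx$ fixed, and round the at most $q$ fractional coordinates down. This lowers $Yx$ by an integral vector $e$ with $\|e\|_1\le q\rho$. Restore $Ee$ with the switches.

The rounded items and the switch items are cheap and number $n^{o(1)}$. So the final excess is at most $r(T)+\frac34h+o(h)$. Finally, $|\lambda_1|$ is the reduced cost of a slack item, which is $O(h/\tau)$. Hence $|\lambda(Ax-b')|=o(h)$, and (2) gives (4). ∎

## 6. Two subroutines

A *cluster* with centre $b$ at height $h$ is a set of states with positions in $b+\frac18Q$, where $b$ is itself a state position. Its *region* is $P=Q\cap D$. In this section we assume $\|e_1\|_P=O(1/\tau)$.

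We say that a base $x^1\in\{0,1\}^X$ *fits* a witness $x^*$ if
$$\sum_i\|a_i\|_P\,|x_i^*-x_i^1|=O(1).$$

**Lemma 9 (absorption).** Take a cluster, a base $x^1$, a set $F\subseteq X$ with at most $K^2$ slack items, and a power of two $\ell\in[K^5,R^{16}]$. Assume $\nu(P)\le n^{\kappa+1}$. In time
$$\tilde O\big(n+\ell^{O(1)}n^{1-\delta_0}\nu(P)\big)$$
we can compute states for $X\setminus F$ that satisfy (N3), with positions in a translate of $\Gamma_\ell\cap O(P\cap U_\ell)$.

Suppose $x^1$ fits the witness $x^*$ of a state in the cluster, and differs from it on at most $\ell$ items of $F$. Then, with high probability, some new state is solved exactly and within budget by $x^*|_{X\setminus F}$, after changing at most $\tau/K$ slack items.

*Proof.* Subtract the columns and the cost of $x^1|_F$ from every state. Keep a table of largest budgets on the set
$$b-A_Fx^1_F+\big(\Gamma_\ell\cap O(P\cap U_\ell)\big).$$
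It has $m=\ell^{O(1)}\nu(P)$ entries.

Flipping an item of $F$ changes the budget by $\pm c_i$ and the position by $\pm a_i$, which we round to $\Gamma_\ell$. Only $O(m)$ distinct moves can connect two table positions.

Use colour coding: split $F$ at random into $\ell^2$ buckets, and allow at most one flip per bucket. Within a bucket, keep the cheapest item for each move. Processing a bucket is then one call to Corollary 6. Repeat $O(\log n)$ times and keep the best budgets. We store the tables, and recover an assignment by backtracking only for the final output.

The total rounding error is at most $\tau/K$, which gives (N3). In each repetition, the flips of $x^*$ land in distinct buckets with probability at least $1/2$. Their partial sums stay in the table, because $x^1$ fits and there are at most $\ell$ flips. The slack items cancel the rounding error. ∎

**Lemma 10 (small clusters).** Suppose $\nu(P)\le R$. Given a base $x^1$, in time $\tilde O(n)$ we either find a completion or fail. If $x^1$ fits the witness of a state in the cluster, we succeed with high probability.

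*Proof.* Absorb $F=\{i:\|a_i\|_P>R^{-15}\}$ with $\ell=R^{16}$. This leaves $R^{O(1)}$ states. We describe a solution by its vector $z$ of flips from $x^1$, and write $u_i=\pm a_i$ for the flip vectors.

*Few classes.* Let $\pi$ drop the first coordinate. Since $ge_1\in\frac12(P\cap U)$, each integer point of $\pi(\frac12(P\cap U))$ lifts to a point of $\Gamma\cap P\cap U$. By (T3), every translate of $O(\pi(P\cap U))$ has $O(R)$ integer points. In particular, $\pi u_i$ takes $O(R)$ values.

Also $Rg\,e_1\notin P$, since otherwise $\nu(P)>R$. A supporting hyperplane of $P$ at its boundary point on the ray through $e_1$ gives a linear functional $o$ with
$$o(e_1)=1,\qquad|o(y)|\le R\tau\|y\|_P.$$
Thus $|o(u_i)|\le\tau R^{-14}$.

Let $o_i=0$ if $|o(u_i)|<1/R$. Otherwise let $o_i$ be $o(u_i)$ rounded to relative precision $R^{-3}$. The pairs $(\pi u_i,o_i)$ divide the items into at most $R^5$ classes. Sort each class by flip cost and store prefix sums.

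*Solving one state.* Let $y$ be the required sum of flips. Minimize the flip cost over fractional $z$ subject to
$$\sum z_i\,\pi u_i=\pi y,\qquad\Big|\sum z_io_i-o(y)\Big|\le\frac\tau4,\qquad\sum z_i|o_i|\le R^2\tau.\tag{5}$$
In terms of class counts, this is a convex piecewise-linear program in at most $R^5$ variables. The ellipsoid method solves it in time $\tilde O(R^{O(1)})$. Its optimum $\bar z$ has at most one fractional item per class.

Among integer class counts within $R^7$ of those of $\bar z$, find the cheapest that satisfy the equation in (5). Use dynamic programming over the classes. Relative to the rounded counts of $\bar z$, partial sums lie in $\pi(P\cap R^{13}U)$, which has $R^{O(1)}$ integer points.

Any such counts violate the inequalities in (5) by $O(\tau/R)$. The rounding of the $o_i$ contributes another $O(\tau/R)$. All other coordinates are exact, so the first-coordinate error is at most $\tau/2$. If the cost is within budget, we have a completion.

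*Success.* Let $z^*$ be the flips of the solution given by Lemma 9. It has $\sum z_i^*|o_i|=O(R\tau)$, so it satisfies both inequalities in (5) with margin $\tau/8$.

We use the proximity argument of [EW]. Order the nonzero differences $(z_i^*-\bar z_i)\pi u_i$, indexed by the items with $z_i^*\ne\bar z_i$, according to (T5) in the norm of $\pi(P\cap U)$. Terms with $\pi u_i=0$ may be placed anywhere. Between consecutive fractional terms, the partial sums lie in one coset of the integer lattice, so they take $O(R)$ values. Erase loops within each such stretch. At most $R^7$ terms remain, and the erased set $I$ has sum zero.

Swap $z^*$ and $\bar z$ on $I$. One resulting vector is within $R^7$ coordinates of $z^*$. It is therefore feasible for (5), and costs at least as much as $\bar z$. So the other vector costs at most as much as $z^*$. That vector is binary, satisfies the equation, and is within $R^7$ coordinates of $\bar z$. Hence the dynamic program succeeds.

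The total time is $\tilde O(n+R^{O(1)}n^{1-\delta_0})=\tilde O(n)$. ∎

## 7. The recursion

### Algorithm

A node processes its states in $\tilde O(1)$ rounds, in two stages. Let $Z=A[0,1]^X$.

**Stage I** removes positions outside $Z$. It applies Section 4 to an auxiliary LP in which all items cost $0$ and there are extra columns $\pm Ne_j$ of cost $1$. Its value function is nonnegative and vanishes exactly on $Z$. We choose $N=n^{O(1)}$ so large that $D\cap U\subseteq S(b,2d)$ for every position $b$.

The heights halve from $2d$ down to $h_{\min}=n^{-O(1)}$. LP values at integer points have denominators $n^{O(1)}$. So we can choose $h_{\min}$ such that, for integer $b$ and $y$,
$$y\in S(b,h_{\min})\iff\phi\text{ is affine on }[b-y,b+y].\tag{6}$$

**Stage II** uses the true LP. Let $H>\sum|c_i|$ be a power of two. The heights halve from $4H$ down to $1/2$.

In each round, partition the surviving states greedily. Pick an unassigned state as a centre $b$, and assign to it all unassigned states in $b+\frac18Q$. We find these states, and compute $\nu(P)$, by listing $\Gamma\cap O(P\cap U)$. Then apply to each cluster the first rule that fits.

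1. If the slack weight $\mu_i$ exceeds the bound $O(1/\tau)$ in (7) below, delete the cluster.
2. If $\nu(P)\le R$, run Lemma 10 and delete the cluster.
3. In Stage I, keep the cluster, unless this is the last round and $b\notin Z$.
4. In Stage II, run the test.
   - On Reduce or Lift, create a child, recurse on it, and delete the cluster.
   - On Dense, look for a completion as described next. If none is found, keep the cluster.

By (6), in the last round of Stage I a cluster lies entirely inside $Z$ or entirely outside it. So all Stage II positions lie in $Z$.

*The Dense case.* Run a dynamic program over the group $\Lambda(X)/\Lambda_0$, in time $\tilde O(nK)$. For each coset, it finds a flip set $T$ of least $r(T)$, breaking ties by cardinality. Such a set has no nonempty zero-sum subset. So $|T|<K$, and no column of $T$ lies in $\Lambda_0$.

For each state $(b',\beta')$, look up the coset of $b'-Ax^0$, if it has one. If the cost bound in (4) is below $\beta'+1$, construct that solution. Costs are integers, so it is a completion.

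*Bases.* For rule 2, put $\omega_i=\|a_i\|_Q$. For a child, put $F=X\setminus X'$ and
$$\omega_i=\|a_i\|_Q+\begin{cases}K^{-4}&i\in F,\\ |\tilde m_i|/K_0&i\in X',\end{cases}$$
where $\tilde m=0$ on Reduce. In both cases let $x_i^1=x_i^0$ if $\omega_i\ge\|a_i\|_D$, and $x_i^1=x_i^D$ otherwise.

*Children.* Absorb $F$ with $\ell=K^5$. The child has items $X'$ and base $x^1|_{X'}$. On Reduce, its polyhedron is $D'=P$.

On Lift, append the row $m$ and put
$$D'=\{(y,s):y\in P,\ |s-\theta y|\le K_0\}.$$
Replace each position $b'$ by all integer points $(b',s)$ with $|s-\theta b'-\tilde mx^1|=O(K_0)$.

Invariants (N1)–(N3) follow from Lemmas 8 and 9. In particular, applying (3) to the slack items gives $|\theta_1|=O(K_0/\tau)$, so $\|e_1\|_{D'}=O(1/\tau)$.

The root has $\Psi\le K\Delta=n^{O(\kappa)}$, and $\Psi$ drops by $K^{1/4}$ in every child. So the depth and the dimension $d$ are $O(\kappa/\delta)$.

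### Correctness

**Lemma 11.** If a node has a tracked state, then with high probability a completion is found or some child has a tracked state.

*Proof.* Let $(b^*,\beta^*)$ be tracked, with witness $x^*$. We show that in each round in which this state is present, the following holds at the round's height $h$.

> (∗) There is a set $T$ with $|T|\le K$ and $\mathrm{gap}(x^*\oplus T)\le2h$, whose columns lie in $6K^{-3}S(b^*,h)$.

In Stage I the gap of $x^*$ is zero. In the first round of Stage II it is at most $2H$. In these rounds take $T=\emptyset$.

Assume (∗), and let $b$ be the centre of the cluster containing $b^*$. By Lemma 7(b), the columns of $T$ lie in $12K^{-3}S$. So $A(x^*\oplus T)\in b+S$, and Lemma 7(c) applies to $x^*\oplus T$.

It also applies after exchanging $\tau/2$ used slack items for unused ones, since this changes neither the sum nor the cost. Moreover, $|x_i^*-x_i^0|\le2|x_i^*-\bar x_i|$. We obtain
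$$\sum_{i\notin T}\mu_i|x_i^*-x_i^0|=O(1),\qquad\sum_i\|a_i\|_Q|x_i^*-x_i^0|=O(1),\qquad\mu_{\rm slack}=O(1/\tau).\tag{7}$$
Thus rule 1 does not delete the cluster. Neither does rule 3, since $b^*\in Z$.

Under rule 2, Reduce or Lift, we have $\sum\omega_i|x_i^*-x_i^0|=O(1)$. For a child this uses two further facts. By (7) and Lemma 8, the witness differs from $x^0$ on $O(K^4)$ items of $F$. Its differences on $X'$ have total $\mu$-weight $O(1)$, so (3) applies to them after scaling.

Together with (1), the choice of $x^1$ now gives
$$\sum_i\max(\omega_i,\|a_i\|_D)\,|x_i^*-x_i^1|=O(1).\tag{8}$$
So $x^1$ fits $x^*$. Under rule 2, Lemma 10 succeeds.

For a child, (8) bounds the flips in $F$ by $O(K^4)\le K^5$, so Lemma 9 applies. It changes at most $\tau/K$ slack items, each of weight $O(1/\tau)$. Hence (8) gives (1) for the child. On Lift it also shows that the witness's new coordinate is among the listed values of $s$. So the child has a tracked state.

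Finally, suppose the outcome is Dense and no completion is found. Let $J$ be the set of items on which $x^*$ and $x^0$ differ. Let $T'\subseteq J$ be minimal such that its flips have the same sum modulo $\Lambda_0$ as those of $J$. Then $|T'|<K$.

The lookup failed and $cx^*\le\beta^*$, so (2) gives $r(T')+h\ge r(J)+1$. Therefore
$$0\le\mathrm{gap}(x^*\oplus T')\le r(J\setminus T')\le h-1.$$
In particular $h\ge1$, so there is another round. By Lemma 7(a) and (b), all columns lie in $K^{-3}S\subseteq6K^{-3}S(b^*,h/2)$. So (∗) holds in that round. The rounds are finite, so one of the earlier cases must occur. ∎

The depth is bounded, so under the promise a completion is found with high probability.

### Running time

**Lemma 12.** In each round at a node, the regions satisfy $\sum_j\nu(P_j)=O(\nu(D))$, and there are $O(1+\nu(D)/R)$ clusters.

*Proof.* Let $b_1,b_2,\dots$ be the centres in order of choice, and let $\gamma=1/(112d)$. Suppose $b_j+\gamma S_j$ and $b_k+\gamma S_k$ share a point $z$, where $j<k$. By Lemma 7(b), $S_k\subseteq3S(z,h)\subseteq6S_j$. Then $b_k-b_j\in7\gamma S_j\subseteq\frac18Q_j$, so $b_k$ would already have been assigned.

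Hence the sets $b_j+(\Gamma\cap\gamma(P_j\cap U))$ are disjoint. By (N2), they lie in one translate of $\Gamma\cap O(D\cap U)$. The first claim follows from (T3).

In the first round every region has mass $\Omega(\nu(D))$, so there are $O(1)$ clusters.

In a later round, each centre survived the previous round in a cluster of mass above $R$. Within a stage, Lemma 7 shows that the new set $S$ contains one sixth of the old one.

Between stages, the centre $b$ lies in $Z$. By (6), the auxiliary set $S(b,h_{\min})$ has the same integer points as the true set $S(b,4H)=\{y:b\pm y\in Z\}$, and it contains one third of the old set.

In both cases (T3) shows that the new region has mass $\Omega(R)$. The second claim follows from the first. ∎

The root has mass $\Theta(K^5\Delta/g)=\Theta(K^{16}/\varepsilon)$. A child has mass at most $(2K_0+1)\nu(P)$. The depth is constant and $K_0=n^{o(1)}$. So every node has mass at most $n^{\kappa+1}$, as Lemma 9 requires.

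By Lemma 12, all nodes and clusters together have mass $\tilde O(K^{17}/\varepsilon)$, and the number of clusters is $\tilde O(K^{17}/(\varepsilon R))$. The work divides as follows.

| Work | Total time |
|---|---|
| LPs, tests, small clusters and item lists, at $\tilde O(nK^2)$ per cluster | $\tilde O(n/(\varepsilon K))$ |
| Listing lattice points and looking up states | $\tilde O(K^{17}/\varepsilon)$ |
| Convolutions for children | $\tilde O(K^{O(1)}n^{1-\delta_0}/\varepsilon)$ |
| Constructing and tracing back one solution | $\tilde O(K^{O(1)}(n+1/\varepsilon))$ |

Recall that $K=\Theta(n^\delta)$, that $\delta$ is a small multiple of $\delta_0$, and that $1/\varepsilon\ge n^{1/3}$. Every row is therefore $\tilde O(n^{1-\delta}/\varepsilon)$. This proves Theorem 3, and with it Theorem 1. ∎

It remains open whether $\delta$ can be made independent of $\kappa$.
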